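\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\title{The Exact Complexity of Optimal Pricing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\NPPP}{\mathrm{NP}^{\mathrm{PP}}}
\newcommand{\FPNPPP}{\mathrm{FP}^{\mathrm{NP}^{\mathrm{PP}}}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\code}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}
\maketitle

\begin{abstract}
We determine the complexity of revenue maximization for one additive buyer with independent values. Daskalakis, Deckelbaum, and Tzamos~\cite{DDT12} proved that pricing a sum of independent two-valued attributes, and hence pricing the grand bundle, is $\#$P-hard. We show that finding an optimal price is complete for $\FPNPPP$, and that deciding whether a revenue target can be met is complete for $\NPPP$. Both results hold when every attribute is a multiple of a fair coin, and also for the grand bundle of identically distributed items. For a seller who may price every bundle we prove that the decision problem is NEXP-complete, and for one who may price lotteries we prove that it is EXP-complete, in both cases with only two values per item. These last two problems, previously known to be $\#$P-hard, therefore have no polynomial-time algorithms, with no complexity assumption.
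\end{abstract}

\section{Introduction}

A seller with one item and one buyer maximizes revenue by posting a price~\cite{Myerson}, and the best price is easy to find from a table of the buyer's value distribution. With many independent items or attributes, a short input describes exponentially many buyer types. The obvious algorithms enumerate the types, and it is natural to ask how much of this work is necessary.

Daskalakis, Deckelbaum, and Tzamos~\cite[Theorem 1]{DDT12} showed that it is $\#$P-hard to price a sum of independent two-valued attributes, or the grand bundle of independent items. For an additive buyer with two values per item, $\#$P-hardness was then proved for the optimal randomized mechanism by the same authors~\cite{DDT14}, and for the optimal deterministic mechanism by Chen, Matikas, Paparas, and Yannakakis~\cite{CMPY}. Recently Liu, Liu, and Wang~\cite{LLW} obtained $\#$P-hardness for identically distributed items with large support, on instances where selling the grand bundle is optimal. To our knowledge these are the strongest lower bounds available. They leave a wide gap, since the evident upper bounds are $\NPPP$ for the grand bundle, EXP for randomized mechanisms, and NEXP for deterministic ones.

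In this paper we show that all three upper bounds are tight, already with two values per item (Theorems~\ref{thm:coins}, \ref{thm:det} and~\ref{thm:lot}). For the grand bundle we also settle the identically distributed case (Theorem~\ref{thm:iid}). It follows that a $\#$P oracle does not suffice to find the best grand bundle price in polynomial time, unless $\NPPP=\mathrm{P}^{\mathrm{PP}}$. By the time hierarchy theorems, the revenue problem for randomized mechanisms is not in P, and the one for deterministic mechanisms is not even in NP.

\smallskip These are results about exact optimization. They are compatible with efficient approximation, such as the scheme of Lin, Shi, and Xie~\cite{LSX}, which finds a nearly optimal menu of lotteries in polynomial time for every fixed relative loss.

In the hard instances of~\cite{CMPY,DDT12,LLW}, the optimum is one of two known mechanisms, and the difficulty lies in evaluating them. A $\#$P oracle solves such instances. To go further we need many candidates whose revenues are equal or nearly so. For the grand bundle, we flatten the revenue curve across exponentially many prices and let a counting function break the ties. For general mechanisms, we use items that are rarely low to impose a cost of our choice on the buyer's utility. The incentive constraints among the remaining items then express a vertex cover problem, or a Horn formula, of exponential size.

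\section{Preliminaries}

The buyer's values for the items are independent and nonnegative. Each distribution is given by listing its rational values and probabilities in binary. A \emph{type} is a vector $v$ of values. A \emph{mechanism} gives each type a vector $q(v)$ of allocation probabilities and a payment $p(v)$, so that the utilities $u(v)=v\cdot q(v)-p(v)$ satisfy
\begin{equation}\label{eq:ic}
u(v)\ge0,\qquad u(v')\ge u(v)+(v'-v)\cdot q(v)\qquad\text{for all types }v,v'.
\end{equation}
Its revenue is $E[p(v)]$. It is \emph{deterministic} if every $q(v)$ is a $0/1$ vector. Deterministic mechanisms correspond to pricings of bundles, and general mechanisms to pricings of lotteries, with ties broken in the seller's favor.

The \emph{gap} $d_i$ of a two-valued item $i$ is its high value minus its low value. If $i$ is low in $v$, we write $v^{+i}$ for the type obtained by raising it. Applying~\eqref{eq:ic} in both directions gives
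\begin{equation}\label{eq:inc}
0\le d_i\,q_i(v)\le u(v^{+i})-u(v)\le d_i .
\end{equation}
We often specify a distribution by \emph{weights} proportional to its probabilities. The weight $\wt(v)$ of a type is the product of the weights of its values. The \emph{loss} of a mechanism is
\[
\sum_v\wt(v)\Big(u(v)+\sum_i v_i\,(1-q_i(v))\Big).
\]
This is the total weight times $E[\sum_iv_i]-E[p(v)]$, so a target for the loss converts in polynomial time to a target for the revenue.

For numbers $a_i$ we write $a(S)=\sum_{i\in S}a_i$, and we write $y_+=\max(y,0)$. Each reduction has a last parameter, a large $\Lambda$ or a small $\epsilon$. Constants in $O(\cdot)$ do not depend on it and are at most $2^{\mathrm{poly}}$ in the input length, so the parameter needs only polynomially many bits.

Hardness of decision problems is under polynomial-time many-one reductions. A search problem is \emph{$\FPNPPP$-complete} if it can be solved in polynomial time with an $\NPPP$ oracle, and every function so computable can be computed in polynomial time given an arbitrary solution to a single instance.

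\smallskip The \emph{counting function} of a Boolean circuit with inputs $(x,y)$, where $x$ is a $k$-bit integer, is the number $f(x)$ of strings $y$ such that $(x,y)$ is accepted. The first lemma is standard. Part (a) is essentially the completeness of E-MAJSAT~\cite{LGM,Toran}, and part (b) is Krentel's argument~\cite{Krentel}.

\begin{lemma}\label{lem:max}
Given a circuit with counting function $f\ge1$, (a) it is $\NPPP$-hard to decide whether $\max f\ge K$ for a given integer $K$, and (b) it is $\FPNPPP$-hard to find a maximizer of $f$.
\end{lemma}

\begin{proof}
GapP, the class of differences of $\#$P functions, is closed under sums and products of polynomially many terms~\cite{FFK}. Adding a large power of two turns a GapP function into a positive counting function. So it suffices to maximize GapP functions.

Take a language in $\NPPP=\mathrm{NP}^{\#\mathrm P}$ and an input $w$. Let $\sigma$ list the nondeterministic choices and the claimed oracle answers of a run. Let $\Delta(w,\sigma)$ be the sum of the squared errors of these answers, plus $1$ if the run does not accept. Then $\Delta\ge0$ is in GapP, and $w$ is in the language exactly when $\max_\sigma(-\Delta(w,\sigma))\ge0$. This proves (a).

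For (b), take a polynomial-time machine making $t$ queries to this language. Claimed answers $b\in\{0,1\}^t$ determine its queries $w_1,\dots,w_t$. Maximize $\sum_i2^{t-i}b_i-2^t\sum_ib_i\Delta(w_i,\sigma_i)$ over $b,\sigma_1,\dots,\sigma_t$. The true answers, with suitable $\sigma_i$, have no penalty and a nonnegative score. A false ``yes'' makes the score negative. Any other incorrect $b$ first errs with a false ``no'', and so scores less than the true answers. Hence every maximizer contains the true answers.
\end{proof}

The second lemma refines the usual digit encoding of circuits by subset sums. Its purpose is to make the outcomes \emph{below} the target easy to count, so that our reductions can compute their revenue targets.

\begin{lemma}\label{lem:enc}
From a circuit we can compute in polynomial time an affine function $\Phi$ on $\{0,1\}^m$, with integer coefficients, such that:
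\begin{enumerate}
\item restriction to the first coordinates is a bijection from the zeros of $\Phi$ to the accepted inputs $(x,y)$;
\item the set $\{z:\Phi(z)<0\}$ is nonempty, and the sum over it of any given polynomial of degree at most two is computable in polynomial time.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s$ have one bit for each input and each gate, inputs first, and at least two bits in all. Using Rosenberg's penalty~\cite{Rosenberg} for AND gates, put
\[
Q(s)=1-s_{\rm out}+\sum_{c=\neg a}(s_a+s_c-1)^2+\sum_{c=a\wedge b}(s_as_b-2s_as_c-2s_bs_c+3s_c).
\]
Then $Q\ge0$, with equality exactly at accepting computations. Number the pairs $i<j$ of coordinates of $s$ by $l=1,\dots,p$. For pair $l$ introduce two bits $g_l,h_l$ and the residual $\rho_l=s_i+s_j-2g_l-h_l\in[-3,2]$. For each $s$, exactly one choice of $(g_l,h_l)$ gives $\rho_l=0$, and it has $g_l=s_is_j$. Obtain an affine function $\tilde Q$ from $Q$ by replacing $s_i^2$ with $s_i$ and $s_is_j$ with $g_l$. Take an integer $B\ge4$ larger than the sum of the absolute coefficients of $\tilde Q$, including the constant, and set
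\[
\Phi(s,g,h)=\tilde Q+\sum_{l=1}^pB^{p+1-l}\rho_l .
\]
If some residual is nonzero, $\Phi$ has the sign of the first such residual. Otherwise $\Phi=Q(s)\ge0$. This proves the first claim.

It also shows that $\{\Phi<0\}$ is the disjoint union of the nonempty sets $\{\rho_1=\dots=\rho_{l-1}=0,\ \rho_l<0\}$. Sum a monomial of degree at most two over the $l$-th set. A pair $(g_{l'},h_{l'})$ that does not occur in the monomial contributes a factor $1$ if $l'<l$ and a factor $4$ if $l'>l$, whatever $s$ is. What remains depends on at most three such pairs and six bits of $s$, which we enumerate.
\end{proof}

Write $x(z)$ for the integer formed by the first $k$ coordinates of $z$. For an integer $\Lambda\ge2^k$ we will use the affine function
\begin{equation}\label{eq:Z}
Z(z)=\Lambda\Phi(z)+x(z)=c_0+\sum_{j=1}^mc_jz_j .
\end{equation}
It takes each value $x\in[0,2^k)$ exactly $f(x)$ times. Its other values are less than $2^k-\Lambda$ (when $\Phi<0$) or at least $\Lambda$ (when $\Phi>0$).

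\section{Complexity of Fair-Coin Attributes}

We begin with the problem of~\cite{DDT12}, in which the seller chooses a single price.

\begin{definition}[Grand Bundle Pricing and Sum-of-Attributes Pricing]
Given independent values $X_1,\dots,X_n$, Grand Bundle Pricing asks for a price $P$ maximizing $R(P)=P\cdot\Pr[\sum_iX_i\ge P]$. Its decision version asks whether $\max_PR(P)$ is at least a given rational. Sum-of-Attributes Pricing (SoAP) is the special case in which each $X_i$ takes two nonnegative integer values.
\end{definition}

The reduction of~\cite{DDT12} uses exponentially small probabilities. Ours uses only the probability $1/2$, so the buyer's value is the sum of a uniformly random subset of a list of integers.

\begin{theorem}\label{thm:coins}
SoAP and Grand Bundle Pricing are $\FPNPPP$-complete, and their decision versions are $\NPPP$-complete. This holds even when each $X_i$ is uniform on $\{0,a_i\}$ for a positive integer $a_i$.
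\end{theorem}

\begin{proof}
Some optimal price lies in the support of $\sum_iX_i$. A nondeterministic machine can guess it and evaluate its revenue with a $\#$P oracle. These prices and revenues have a common denominator of polynomial length, so binary search with an $\NPPP$ oracle finds the optimal revenue and then an optimal price.

For hardness we reduce from Lemma~\ref{lem:max}. The plan is to make the revenue curve a parabola, with a small copy of $f$ added at its vertex. The parabola will be flat enough for $f$ to decide among nearby prices, and curved enough to exclude distant ones.

\step{The instance.} Take $Z$ from~\eqref{eq:Z} with $\Lambda\ge2^{k+2}$ large, and let $z$ be uniform. Put $T=-\min Z$ and $A_0=\sum_{j\ge1}|c_j|$. After complementing the bits with $c_j<0$, the variable $Z+T$ is a sum of independent attributes uniform on $\{0,|c_j|\}$; those with $c_j=0$ can be dropped. Since $\Phi$ takes both a negative value and the value zero, $\Lambda/2\le T\le A_0=O(\Lambda)$. Let $H$ be the power of two in $[100A_0,200A_0)$, and put
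\[
g=\lfloor(H+A_0-4T)/3\rfloor,\qquad A=A_0+g,\qquad\text{so that}\quad0.32H\le g\le A\le0.35H .
\]
Let $b_0,\dots,b_3$ be new fair bits. Let $U$ be uniform on $\{0,\dots,H-1\}$, which takes $\log_2H$ further attributes. The buyer's value is $Y+W$, where
\[
Y=Z+T+gb_0,\qquad W=U+(H-1)b_1+(H+1)b_2+2Hb_3 .
\]

\step{The revenue curve.} The $8H$ equally likely outcomes of $W$ form eight runs of $H$ consecutive integers, starting at $0,\,H-1,\,H+1,\,2H,\,2H,\,3H-1,\,3H+1,\,4H$. Exactly $H+2$ outcomes are at most $H$. Each integer from $H+1$ to $4H-2$ occurs twice, except that $2H-1$ and $3H$ occur once, and $2H$ and $3H-1$ occur three times. So for integers $H<s<4H$,
\[
8H\Pr[W\ge s]=9H-2s+\one[s=2H]-\one[s=3H].
\]
The variable $Y$ lies in $[0,A]$ and has mean $A/2$. Put $P_0=(9H+A)/4$. Averaging over $Y$ gives, for integers $H+A<P<4H$,
\begin{equation}\label{eq:parabola}
8H\,R(P)-2P_0^2=-2(P-P_0)^2+P\,\big(\Pr[Y=P-2H]-\Pr[Y=P-3H]\big).
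\end{equation}
Let $P_1=2H+T+g$. Our choice of $g$ gives $0\le P_0-P_1\le1/2$. As $P_0\ge2.33H$ and $P_1<3H$, equation~\eqref{eq:parabola} gives $R(P_1)>1.35H$. Now consider an integer price $P=P_1+x$.
\begin{enumerate}
\item If $P\le H+A$, the revenue is at most $1.35H$.
\item If $P\ge4H$, the sale probability is at most $\Pr[W\ge4H-A]=(H+2A)/(8H)$. Since $Y+W<6H$, the revenue is less than $1.3H$.
\item If $H+A<P<4H$ and $|x|>\Lambda/4$, then \eqref{eq:parabola} is at most $4H-2(\Lambda/4-1)^2$. This is negative for large $\Lambda$, because $H=O(\Lambda)$.
\item If $|x|\le\Lambda/4$, then $H+A<P<3H$. Since $T+g+x>A_0$, the event $Y=P-2H$ means that $b_0=1$ and $Z=x$. For $x\notin[0,2^k)$ this is impossible, and \eqref{eq:parabola} is at most $0$. For $x\in[0,2^k)$ it has probability $2^{-m-1}f(x)$, and \eqref{eq:parabola} is within $3\cdot4^k$ of $\sigma f(x)$, where $\sigma=2^{-m-1}P_1$.
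\end{enumerate}
For large $\Lambda$ we have $3\cdot4^k<\sigma/2$. As $f\ge1$, every optimal price is then $P_1+x$ for a maximizer $x$ of $f$. Moreover $\max f\ge K$ if and only if the optimal revenue is at least $\big(2P_0^2+\sigma(K-\frac12)\big)/(8H)$.
\end{proof}

\section{Complexity of Identically Distributed Items}

If the items are identically distributed on a fixed number of values, their sum has polynomial support and is easy to price. We now let the support grow. As in the $\#$P-hardness proof of~\cite{LLW}, we use rare values with a digit encoding in which each solution appears $m!$ times. The new step is to balance the sales gained by each price reduction against its cost, over exponentially many prices.

\begin{theorem}\label{thm:iid}
Grand Bundle Pricing is $\FPNPPP$-complete, and its decision version is $\NPPP$-complete, even when the items are identically distributed.
\end{theorem}

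\begin{proof}
Only hardness remains to be shown. Let $f\ge1$ be a counting function, and let $N$ be the number of strings $y$. Define $g(2x)=N+f(x)$ and $g(2x+1)=N-f(x)$. This is again a counting function, since $N-f(x)$ counts rejected strings. With $G(t)=\sum_{s\le t}g(s)$, for $0\le t<2^{k+1}$ we have
\begin{equation}\label{eq:G}
G(t)-Nt=\begin{cases}N+f(t/2)&t\text{ even},\\ N&t\text{ odd}.\end{cases}
\end{equation}
Apply Lemma~\ref{lem:enc} to a circuit for $g$. Write $\Phi(z)=\sum_j\Phi_j(z_j)$ and $x(z)=\sum_jJ_j(z_j)$ with integer terms and $J_j\ge0$. Let $\tau_j=(m+1)^j$ for $j<m$, and $\tau_m=-\sum_{j<m}\tau_j$. Take an integer $\Gamma>m\max|\Phi_j(b)|$, and put
\[
I_j(b)=\Gamma\tau_j+\Phi_j(b),\qquad\theta=\frac1{4m\max|I_j(b)|},\qquad\beta=m!\,\epsilon^m,\qquad\eta=m\beta N .
\]
There are $m$ items. With weight $1$ an item is unlabeled and has value $1$. For each $j\in[m]$ and $b\in\{0,1\}$, with weight $\epsilon$ it has label $(j,b)$ and value $1-\theta I_j(b)-\eta J_j(b)$. The bundle is worth $m-\theta I-\eta J$, where $I$ and $J$ sum over the labels drawn. For small $\epsilon$, all values are positive and $0\le\eta J<\theta/2$.

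Let $n_j$ count the labels with first entry $j$. The $\tau$-terms contribute $\Gamma\sum_{j<m}(n_j-n_m)(m+1)^j$ to $I$. So if the $n_j$ are not all equal, $I$ has the sign of the last nonzero difference $n_j-n_m$. If they are all equal, then either there are no labels, or the labels spell a string $z$ and $(I,J)=(\Phi(z),x(z))$. Each $z$ is spelled with total weight $\beta$.

Let $W_0=1+O(\epsilon)$ be one plus the weight of the event $I<0$. We can compute $W_0$ in polynomial time. Outcomes that spell a string are handled by Lemma~\ref{lem:enc}. For the others, enumerate the last index $j$ with $n_j\ne n_m$ and the numbers $n_j<n_m$. Each such case has a multinomial weight, in which unlabeled items and labels with first entry below $j$ form one category.

We measure revenue in units of weight. The price $m$ earns at least $m$. Every optimal price is a possible bundle value, and there are three kinds.
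\begin{enumerate}
\item A price with $I<0$ lies in $(m,m+1)$ and earns $O(\epsilon)$.
\item A price with $I>0$ earns at most $(m-\theta)(1+O(\epsilon))<m$.
\item A price with $I=0$ is $m-\eta t$ for an integer $0\le t<2^{k+1}$. Any price of this form earns
\[
(m-\eta t)\big(W_0+\beta G(t)\big)=mW_0+m\beta\big(G(t)-Nt+O(\epsilon)\big).
\]
\end{enumerate}
Make the last error smaller than $1/2$. By~\eqref{eq:G}, every optimal price is $m-2\eta x$ for a maximizer $x$ of $f$. It earns at least $mW_0+m\beta(N+K-\frac12)$ exactly when $\max f\ge K$.
\end{proof}

\section{Complexity of Pricing All Bundles}

A seller who may price every subset has exponentially many decisions to make. We show that independence of the values does not make them easier.

\begin{definition}[The Bundle Pricing Problem]
Given independent value distributions and a rational target, decide whether some deterministic mechanism has revenue at least the target.
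\end{definition}

This section and the next use items that are rarely low, which we call \emph{probes}. They are sold much as in the discounted item pricings of~\cite{CMPY}: a buyer takes all of them when the gaps of his low probes add up to no more than his discount. The following lemma supplies the gaps. In it we read $y$ as a nonnegative integer.

\begin{lemma}\label{lem:probe}
Given a circuit, let $m$ be as in Lemma~\ref{lem:enc}. For any integer $\Lambda\ge2^k$ we can compute in polynomial time positive integers $T,d_1,\dots,d_{2m}$ and nonnegative integers $e_1,\dots,e_{2m}$ such that:
\begin{enumerate}
\item the sets $L\subseteq[2m]$ with $T\le d(L)<T+\Lambda$ are in bijection with the accepted inputs $(x,y)$, and the set for $(x,y)$ has $|L|=m$, $d(L)=T+x$ and $e(L)=y$;
\item the family $\mathcal B=\{L:d(L)<T\}$ contains all sets of size less than $m$, and none of size more than $m$;
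\item the number of members of $\mathcal B$ that have a given size and contain a given set of at most two elements is computable in polynomial time.
\end{enumerate}
\end{lemma}

\begin{proof}
Index the elements by pairs $(j,b)\in[m]\times\{0,1\}$. With the coefficients of~\eqref{eq:Z}, put $\Gamma=\Lambda+\sum_{j\ge0}|c_j|$, $C=3^{m+2}\Gamma$, and
\[
d_{j,b}=C+3^j\Gamma+bc_j,\qquad T=mC+\Gamma\sum_{j=1}^m3^j-c_0 .
\]
If coordinate $j$ holds a bit of $y$, let $e_{j,1}$ be its place value. All other $e_{j,b}$ are zero. If $L$ has $n_j$ elements with first entry $j$, then
\[
d(L)-T=(|L|-m)C+\Gamma\sum_j3^j(n_j-1)+\Big(c_0+\sum_{(j,1)\in L}c_j\Big).
\]
When all $n_j=1$, the set spells a string $z$ and this equals $Z(z)$. Otherwise it exceeds $\Lambda$ in absolute value. Its sign is then that of $|L|-m$ or, if $|L|=m$, that of the last nonzero $n_j-1$. The first two claims follow.

For the third, sets of size less than $m$ are counted by binomial coefficients, and sets that spell a string by Lemma~\ref{lem:enc}. Every other member of $\mathcal B$ has, for a unique $j$, one element from each pair after $j$, none from pair $j$, and any $j$ elements from the earlier pairs. For each $j$ the required count is zero or a power of two times a binomial coefficient.
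\end{proof}

For $a\in\{0,1\}^\ell$ let $\code a=\{2j-a_j:j\in[\ell]\}\subseteq[2\ell]$. These \emph{codes} all have size $\ell$, so none contains another.

\begin{theorem}\label{thm:det}
Bundle Pricing is NEXP-complete, even when every item has two possible values.
\end{theorem}

\begin{proof}
For membership, guess every $q(v)$ and solve the remaining linear program of exponential size.

For hardness, let $G$ be a simple graph on the $N=2^\ell$ vertices $\{0,1\}^\ell$, given by an adjacency circuit, and let $\tau$ be the size of its smallest vertex cover. Deciding whether $\tau$ is at most a given integer is NEXP-hard.\footnote{Satisfiability of a 3-CNF formula whose clauses are listed by a circuit is NEXP-complete~\cite{PY},~\cite[Section 20.1]{Pap}. Take a vertex for each occurrence of a literal, join occurrences that share a clause or are complementary, and pad with isolated vertices. The formula is satisfiable exactly when $\tau$ is at most twice the number of clauses.} We first express $\tau$ by a labeling problem on a hypercube. We then express the labeling problem as a pricing problem with an artificial cost on the buyer's utility. Finally we create that cost with probes.

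\step{Step 1: a labeling problem.} Let $n=4\ell$, and view subsets of $[n]$ as pairs of subsets of $[2\ell]$. Put
\[
D_a=(\code a,\emptyset),\qquad M_{ab}=(\code a,\code b),\qquad U_b=([2\ell],\code b).
\]
A \emph{labeling} is a pair of nondecreasing functions $r_0,r_1:2^{[n]}\to\{0,\dots,5\}$ with $0\le r_1-r_0\le3$. A set $S$ is \emph{open} if $r_1(S)-r_0(S)=3$. Each set has a list of labels:
\begin{center}
\begin{tabular}{ccccc}
$|S|<2\ell$&$M_{ab}$, $ab$ an edge&$M_{aa}$&other sets of size $2\ell$&$|S|>2\ell$\\\hline
$\{0,2\}$&$\{0,2,3,5\}$&$\{1,2,4\}$&$\{2\}$&$\{3,5\}$
\end{tabular}
\end{center}
Let $\kappa=8^{2\ell}\ge4N$. A label $r$ that is not on the list of $S$ has cost $\gamma_S(r)=9^n+2N+1$. Label $0$ at $D_a$ and label $5$ at $U_b$ cost $\kappa/2+1$. When $ab$ is an edge, each listed label at $M_{ab}$ costs $\kappa/2$. All other costs are zero. We claim that
\[
\Theta=\sum_S\Big(\gamma_S(r_0(S))+\gamma_S(r_1(S))-8^{|S|}\,\one[S\text{ is open}]\Big)
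\]
has minimum $2\tau$ over all labelings. Given a vertex cover $X$, choose $(r_0,r_1)$ as follows.
\begin{itemize}
\item If $|S|<2\ell$, use $(2,2)$ if $S\supseteq D_a$ for some $a\notin X$, and $(0,2)$ otherwise.
\item If $|S|>2\ell$, use $(3,3)$ if $S\subseteq U_b$ for some $b\notin X$, and $(3,5)$ otherwise.
\item At $M_{ab}$ with $ab$ an edge, use $(0,3)$ if $a\in X$ and $(2,5)$ otherwise. At $M_{aa}$ with $a\in X$, use $(1,4)$. At all other sets of size $2\ell$, use $(2,2)$.
\end{itemize}
If $r_0(M_{ab})<2$ then $a\in X$, so $r_0=0$ on all proper subsets. If $r_1(M_{ab})>3$ then $b\in X$, so $r_1=5$ on all proper supersets. Hence both functions are nondecreasing, and $\Theta=(\kappa+2)|X|-\kappa|X|=2|X|$.

Conversely, take a labeling with $\Theta\le2N$. It uses only listed labels, since $\sum_S8^{|S|}=9^n$. Let $X=\{a:r_0(D_a)=0\}$ and $Y=\{b:r_1(U_b)=5\}$. Only the sets $M_{aa}$ and the sets $M_{ab}$ of edges can be open. By monotonicity, the former requires $a\in X\cap Y$, and the latter requires $a\in X$ or $b\in Y$. Therefore
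\[
\Theta\ge2|X\cap Y|+(\kappa/2+1)\,|X\triangle Y|+\kappa\,\big|\{(a,b):ab\text{ an edge},\ a\notin X,\ b\notin Y\}\big| .
\]
So $X=Y$ is a vertex cover and $\Theta\ge2\tau$, proving the claim.

\step{Step 2: a cost on utility.} We introduce $2n+1$ \emph{base items}. For each $i\in[n]$ there is a pair of items, each with gap $\delta_i=6\cdot3^{i-1}$, low weight $1$ and high weight $2$. The last item $*$ has gap $3$ and both weights $1$. The total weight of the base types is $W=2\cdot9^n$.

Call a nonnegative integer function $V$ on base types \emph{admissible} if $V(v^{+j})-V(v)$ always lies between $0$ and the gap of $j$. When it equals the gap, we say that $j$ is \emph{tight} at $v$. Call $V$ \emph{coherent} if, at every $v$, raising all tight items together increases $V$ by the sum of their gaps. Define
\[
\Psi(V)=\sum_v\wt(v)\Big(c(V(v))+\sum_{j\text{ low and not tight at }v}\alpha_j\Big),
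\]
with $c$ and $\alpha_j$ as follows. The numbers $\delta(Q)+r$, for $Q\subseteq[n]$ and $r\in\{0,\dots,5\}$, are distinct. We call them \emph{allowed} and put
\[
c(\delta(Q)+r)=\sum_{R\subseteq Q}(-1)^{|Q\setminus R|}\,4^{n-|R|}\gamma_R(r).
\]
These costs are at most $B_0=5^n(9^n+2N+1)$ in absolute value. Let $\alpha_*=4^n$, and let all other $\alpha_j$ equal $\alpha=3W(B_0+4^n)$. Put $A=4n9^{n-1}$ and $B=\alpha(A+1)$, and let $c=B$ on all numbers that are not allowed. We claim that the minimum of $\Psi$ over admissible functions is
\begin{equation}\label{eq:psi}
\Psi^*=\alpha A+4^n(9^n+2\tau),
\end{equation}
and that it is attained by a coherent function with allowed values.

Suppose $V$ has allowed values. Fix all items outside pair $i$. There are two ways to raise the two items of the pair one after the other. On neither can both steps be tight, since two allowed numbers never differ by $2\delta_i$ with an allowed number halfway between them: the first step would set the $i$-th ternary digit of $\lfloor V/6\rfloor$ to $1$, and the second to $2$. Relative to the weight of the fixed items, a first step that is not tight costs $\alpha$, and a second step that is not tight costs $2\alpha$. Call $V$ \emph{regular} if its values are allowed and all second steps are tight. The paired items contribute exactly $\alpha A$ to $\Psi$ when $V$ is regular, and at least $\alpha(A+1)$ for any other $V$ with allowed values. Thus a regular $V$ has $\Psi\le\alpha A+W(B_0+4^n)$, while every other admissible $V$ has $\Psi\ge B-WB_0$, which is larger.

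For a base type $v$, let $Q$ be the set of pairs with two high items, let $S\supseteq Q$ be the set with at least one, and let $b\in\{0,1\}$ indicate whether $*$ is high. The regular admissible functions are exactly those of the form
\[
V(v)=\delta(Q)+r_b(S)\qquad\text{for a labeling }(r_0,r_1).
\]
Indeed, tightness of second steps says that $V(v)-\delta(Q)$ is a function $r_b(S)$ of $S$ and $b$ alone. Admissibility makes $r_b$ nondecreasing and gives $0\le r_1-r_0\le3$. Allowed values give $r_b(\emptyset)\ge0$ and $r_b([n])\le5$. Conversely every labeling defines such a function, as $\delta_i>5$. This function is coherent, because raising tight items does not change $S$.

The types with given $Q,S,b$ have total weight $4^{|S|}$. By M\"obius inversion, $4^{|S|}\sum_{Q\subseteq S}c(\delta(Q)+r)=4^n\gamma_S(r)$. Item $*$ costs $4^n8^{|S|}$ for each $S$ that is not open. Hence $\Psi(V)=\alpha A+4^n(9^n+\Theta)$, which proves~\eqref{eq:psi}.

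\step{Step 3: creating the cost.} Let $M=\delta([n])+6$, so that $c(x)=B$ for $x\ge M$. Let $\lambda=2^{n+1}B$, and put
\[
f(x)=\lambda-c(x)+c(x-1)\quad\text{for }1\le x\le M,\qquad f(x)=0\quad\text{otherwise}.
\]
Each $c(x)$ is a sum of $2^n$ polynomial-time computable integers in $[-B,B]$. So $f(x)$ is a sum of $2^n$ such integers in $[0,4B]$, and we can build a circuit with counting function $f$. Apply Lemma~\ref{lem:probe} with $\Lambda\ge\max(2^k,4^m+2B)$. Let $\nu$ be the number of $m$-element sets outside $\mathcal B$, which we can compute. For real $y\ge0$, let $\nu(y)$ be the number of $m$-element sets with $d(L)>T+y$. Then
\begin{equation}\label{eq:cost}
\lambda y+\nu(y)-\nu\ \ge\ c(\lfloor y\rfloor)-c(0),\qquad\text{with equality for }y\in\{0,\dots,M\}.
\end{equation}
For $y<\Lambda$ this follows by telescoping $\nu-\nu(y)=\sum_{x\le y}f(x)$. For $y\ge\Lambda$ the left side is at least $\Lambda-4^m\ge2B$.

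We can now complete the instance. Base item $j$ has low value $\alpha_j/\lambda$. There are $2m$ probes, with gaps $d_1,\dots,d_{2m}$ and low weight $\epsilon^2$. One further probe, the \emph{anchor}, has gap $d_0=T$ and low weight $\epsilon^{2m-1}$. Every probe has high value $H=\epsilon^{-2m}/(m\lambda)$, with weight $1$. We write a type as $(v,L)$, where $v$ is its base type and $L$ is its set of low probes. Call $L$ \emph{critical} if it has $m$ elements and omits the anchor. We show that the minimum loss $\mathcal L$ of a deterministic mechanism satisfies
\begin{equation}\label{eq:detloss}
\lambda\mathcal L=W\big(\lambda T+\nu-c(0)\big)+\Psi^*+O(\epsilon).
\end{equation}
By~\eqref{eq:psi}, for small $\epsilon$ a computable target for the loss then decides the vertex cover instance.

For the upper bound take a coherent minimizer $V$ with allowed values. For each $v$, offer a bundle $O_v$ of all probes and all base items that are high or tight at $v$. Price it so that $(v,\emptyset)$ gets utility $T+V(v)$. Also offer every set of probes at $H$ per item. Let $\hat v$ be $v$ with its tight items raised. By coherence, a type $(v',L)$ gets from $O_v$ the utility $T+V(\hat v)-d(L)$, minus the gaps of the items high in $\hat v$ and low in $v'$. By admissibility this is at most $T+V(v')-d(L)$. So we obtain a mechanism by giving $(v,L)$ the bundle $O_v$ if $d(L)\le T+V(v)$, and only its high probes otherwise. The contributions to the loss, divided by $\wt(v)$, are as follows.
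\begin{itemize}
\item The type $(v,\emptyset)$ contributes $T+V(v)$, plus $\alpha_j/\lambda$ for each low $j$ that is not tight.
\item The types with $L\neq\emptyset$ that buy $O_v$ contribute $O(\epsilon)$.
\item Each of the $\nu(V(v))$ critical types that do not buy $O_v$ contributes $\epsilon^{2m}(mH+O(1))=1/\lambda+O(\epsilon)$.
\item In all remaining types, $L$ has more than $m$ elements or contains the anchor and another probe. They contribute $O(\epsilon^{2m+1}H)=O(\epsilon)$.
\end{itemize}
Together with the equality in~\eqref{eq:cost}, this gives the upper bound in~\eqref{eq:detloss}.

For the lower bound take an optimal deterministic mechanism. We have just seen that its loss is $O(1)$. So every type of weight at least $\epsilon^{2m-1}$ receives all probes, since withholding one would cost $\Omega(1/\epsilon)$. Applied to the type whose only low probe is the anchor, this and~\eqref{eq:inc} give $y(v):=u(v,\emptyset)-T\ge0$. Suppose that $L$ is critical and that $(v,L)$ receives a nonempty set $J\subseteq L$. The type $(v,L\setminus J)$ receives all probes, so two applications of~\eqref{eq:ic} give
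\[
u(v,\emptyset)\ge u(v,L\setminus J)+d(L\setminus J)\ge d(J)+d(L\setminus J)=d(L).
\]
Hence the $\nu(y(v))$ critical types with $d(L)>T+y(v)$ receive none of their low probes. Each contributes at least $\wt(v)/\lambda-O(\epsilon)$ to the loss. Finally, by~\eqref{eq:inc} the function $V=\lfloor y\rfloor$ is admissible, and every low base item received by $(v,\emptyset)$ is tight at $v$. Adding the contributions of the types $(v,\emptyset)$ and using~\eqref{eq:cost} and $\Psi(V)\ge\Psi^*$ gives the lower bound in~\eqref{eq:detloss}.
\end{proof}

\section{Complexity of Pricing Lotteries}

With lotteries the seller's problem is a linear program of exponential size. We show that it is as hard as any exponential-time computation. The reduction must be exact, because an infeasible system of this size can be within a doubly exponentially small error of feasibility.

\begin{definition}[The Lottery Pricing Problem]
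Given independent value distributions and a rational target, decide whether some mechanism has revenue at least the target.
\end{definition}

A \emph{square} $(S;i,j)$ consists of the sets $S$, $S+i$, $S+j$, $S+i+j$, where $i,j\notin S$ are distinct. The \emph{second difference} of a set function $g$ on it is $g(S)-g(S+i)-g(S+j)+g(S+i+j)$. The function is \emph{supermodular} if all its second differences are nonnegative.

We use the relaxation of~\cite{DDT14}, which keeps the incentive constraints between neighboring types and is exact when the utility is supermodular. In that paper the instance is designed so that the relaxed optimum is supermodular. We will instead make the set of relaxed optima a large box, and ask whether it contains a supermodular point. The next lemma shows that this question is hard. It is a succinct version, with intervals, of the extension problem studied by Seshadhri and Vondr\'ak~\cite{SV}.

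\begin{lemma}\label{lem:sandwich}
Given circuits computing integer functions $\lo\le\hi$ on $2^{[n]}$, it is EXP-hard to decide whether some real supermodular $g$ satisfies $\lo\le g\le\hi$.
\end{lemma}

\begin{proof}
We start from a succinct form of Cook's path systems~\cite{Cook}. Circuits recognize a set of \emph{sources} in $\{0,1\}^\ell$ and a set of \emph{rules} $(a,a',b)$, none of the form $(a,a,a)$. Sources are derivable, and $b$ is derivable if there is a rule $(a,a',b)$ with $a$ and $a'$ derivable. It is EXP-hard to decide whether a given non-source $t$ is \emph{not} derivable. Indeed, for an exponential-time one-tape machine, let the strings be statements about the contents (including head and state) of one cell, or two adjacent cells, at one time. The sources describe the initial tape and the boundary cells. Rules combine two cells into a pair, and a pair and a third cell into the next content of the middle cell. Exactly the true statements are derivable, and $t$ says that the machine ends by rejecting.

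The ground set consists of an element $*$, the elements $1,\dots,5$, and a disjoint set of \emph{address} elements. The address elements are three copies of $[2\ell]$ and one marker. We write $(a,a',b)$ also for the address set with the codes $\code a,\code{a'},\code b$ in its three blocks. We allow $\emptyset$ for an empty block, and a superscript $+$ adds the marker. For an address set $S$ and $R\subseteq[5]$, the bounds will say that $g$ has the form
\begin{align*}
g(S\cup R)&=\varphi(S\cup R)+\beta_S(R),\\
g(S\cup R\cup\{*\})&=\varphi(S\cup R\cup\{*\})+\beta_S(R)+h_R(S).
\end{align*}
Here $\varphi$ and $\beta_S$ are fixed functions defined below. The unknowns $h_1$ and $h_{2345}$ take values in $[-1,0]$. The unknowns $h_{123},h_{124},h_{1234},h_{45},h_5$ take values in $[0,1]$. All other $h_R$ are zero. We further require $h_{2345}(\emptyset,\emptyset,b)$ to be $-1$ when $b$ is a source, and $0$ when $b=t$.

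The function $\varphi$ is $400$ times the number of pairs of elements in its argument, not counting pairs within $[5]$ or pairs made of $*$ and an address element. To define $\beta_S$ we use the following table, which assigns at most one square in $2^{[5]}$ to each address.
\begin{center}
\begin{tabular}{llcl}
address $S$&square&$\sigma$&inequality at $S$\\\hline
$(\emptyset,\emptyset,b)$&$(\{4,5\};2,3)$&$0$&$h_{2345}+h_{45}\ge0$\\
$(\emptyset,\emptyset,b)^+$&$(\{5\};3,4)$&$0$&$h_{45}\le h_5$\\
$(b,b,b)^+$&$(\emptyset;1,5)$&$0$&$h_5+h_1\le0$\\
$(b,\emptyset,\emptyset)$&$(\{1\};2,3)$&$0$&$h_1+h_{123}\ge0$\\
$(\emptyset,b,\emptyset)$&$(\{1\};2,4)$&$0$&$h_1+h_{124}\ge0$\\
$(a,a',b)$, for a rule&$(\{1,2\};3,4)$&$1$&$h_{123}+h_{124}\le1+h_{1234}$\\
$(a,a',b)^+$, for a rule&$(\{2,3,4\};1,5)$&$0$&$h_{1234}+h_{2345}\le0$
\end{tabular}
\end{center}
For $S$ not in the table let $\beta_S(R)=8\binom{|R|}2$. For $S$ in the table start from $(8+\sigma)\binom{|R|}2$, add $2$ at the two middle sets of its square, and subtract $2$ at the top and bottom sets. The second difference of $\beta_S$ is then $\sigma$ on that square. It is at least $4$ on every other square, since two squares share at most two sets.

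Consider the second differences of $g$ in a pair of directions. If the pair is counted by $\varphi$, they are nonnegative, as $|\beta_S|+|h_R|<100$. If the pair is $*$ and an address element $i$, they equal $h_R(S+i)-h_R(S)$. If the pair lies in $[5]$, they are automatically nonnegative except on the squares of the table with $*$ present, where they give the stated inequalities. So $g$ is supermodular exactly when every $h_R$ is nondecreasing and the inequalities of the table hold.

Suppose these conditions hold, and say that $b$ is \emph{on} if $h_{2345}(\emptyset,\emptyset,b)=-1$. If $b$ is on, the first five rows and monotonicity give in turn $h_{45}=1$, $h_5=1$, $h_1=-1$, and finally $h_{123}(b,\emptyset,\emptyset)=h_{124}(\emptyset,b,\emptyset)=1$. If $(a,a',b)$ is a rule with $a$ and $a'$ on, the last two rows and monotonicity then show that $b$ is on. So every derivable string is on, and $t$ is not derivable.

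Conversely, suppose that $t$ is not derivable. Let $h_{123}$, $h_{124}$ and $h_{45}=h_5$ be the indicators that the first, second and third block, respectively, contains the code of a derivable string. Let $h_{1234}=h_{123}h_{124}$. Let $-h_{2345}$ be the indicator that the third block is contained in the code of a derivable string. Let $-h_1$ be the indicator that each of the first two blocks is contained in such a code. These functions are nondecreasing, and they satisfy the bounds and each row of the table.
\end{proof}

\begin{theorem}\label{thm:lot}
Lottery Pricing is EXP-complete, even when every item has two possible values.
\end{theorem}

\begin{proof}
Membership follows by solving the linear program~\eqref{eq:ic}. For hardness we reduce from Lemma~\ref{lem:sandwich}. We will bound the loss from below by a sum of convex functions, one for each $S\subseteq[n]$. The function for $S$ will be minimized exactly on a translate of $[\lo(S),\hi(S)]$.

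\step{Step 1: the breakpoints.} Let the integer $B\ge1$ bound $|\lo|$ and $|\hi|$. Identify $S$ with $s=\sum_{i\in S}2^{i-1}$, and let $K=6\cdot2^n$. Define $\pi(6s),\dots,\pi(6s+5)$ to be $20Bs$ plus, respectively,
\[
B+\lo(S),\quad5B-2\lo(S),\quad9B+\lo(S),\quad9B+\hi(S),\quad13B-2\hi(S),\quad17B+\hi(S).
\]
This sequence is nonnegative and strictly increasing, except that $\pi(6s+2)$ may equal $\pi(6s+3)$. The four outer terms serve to make the revenue target computable. Apply Lemma~\ref{lem:probe} to a circuit that accepts $(x,y)$ when $y<K$ and $x=\pi(y)$. We get $m$-element sets $L_0,\dots,L_{K-1}$ with $d(L_y)=T+\pi(y)$ and $e(L_y)=y$. Every other set lies in $\mathcal B$ or has $d(L)>T+\pi(K-1)$.

\step{Step 2: the slopes.} Give each $L\subseteq[2m]$ the weight $\epsilon^{|L|}$, and let $E$ be expectation under these weights. Define
\[
P=\sum_{L\in\mathcal B}\epsilon^{|L|-m},\qquad
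\mu=\frac{P+1+2E[e(L)\mid\mathcal B]}{m-E[\,|L|\mid\mathcal B]},\qquad
\omega_j=\mu+2e_j,\qquad w=m\mu-1-P .
\]
All of these are computable by Lemma~\ref{lem:probe}. The choice of $\mu$ gives $E[\omega(L)\mid\mathcal B]=w$. Also $\omega(L_y)-w=P+1+2y$. So for every real $t$ and integer $0\le r\le K$,
\begin{equation}\label{eq:slope}
\sum_{L\in\mathcal B\cup\{L_0,\dots,L_{r-1}\}}\epsilon^{|L|-m}\big(\omega(L)-w-t\big)=-Pt+\sum_{y<r}(P+1+2y-t)=(P+r)(r-t).
\end{equation}
Since $\emptyset\in\mathcal B$, both conditional expectations in the definition of $\mu$ are $O(\epsilon)$. Hence $\mu\ge\epsilon^{-m}/m$ and $w=O(\epsilon)(\mu+1)$. Fix $\epsilon$ small enough that $\mu>w+K$. Then $\omega(L)>w+K$ for every nonempty $L$. Together with~\eqref{eq:slope} for $r=t=K$, this gives $E[\omega(L)]\ge w+K$. We may therefore define $\theta>0$ by
\[
1/\theta=E[\omega(L)]-w-3\cdot2^n,\qquad\text{where }E[\omega(L)]=\frac{\epsilon}{1+\epsilon}\sum_j\omega_j .
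\]

\step{Step 3: the instance.} Base item $i\in[n]$ has gap $20B\cdot2^i$ and both weights $1$. Its low value is $\rho_i=3\theta\cdot2^{i-1}$ times its gap. Probe $j$ has gap $d_j$, high weight $1$ and low weight $\epsilon$. Its low value is $\rho_j=\theta\omega_j/(1+\epsilon)$ times its gap. A type is a pair $(S,L)$, listing its high base items and its low probes.

Take any mechanism. By~\eqref{eq:inc}, its loss is at least
\begin{equation}\label{eq:relax}
\sum_v\wt(v)\Big(u(v)+\sum_{i\text{ low in }v}\big(v_i-\rho_i\,(u(v^{+i})-u(v))\big)\Big),
\end{equation}
where $i$ ranges over items of both kinds. Equality holds exactly when
\begin{equation}\label{eq:alloc}
q_i(v)=1\text{ for high }i,\qquad q_i(v)=\frac{u(v^{+i})-u(v)}{\text{gap of }i}\text{ for low }i .
\end{equation}
Expression~\eqref{eq:relax} is affine in $u$. Its constant term $A$ is computable by linearity of expectation. The coefficient of $u(S,L)$ is
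\[
\epsilon^{|L|}\Big(1+\sum_{i\in[n]\setminus S}\rho_i-\sum_{i\in S}\rho_i+\sum_{\text{probes }j\in L}\rho_j-\epsilon\sum_{\text{probes }j\notin L}\rho_j\Big)=\theta\epsilon^{|L|}\big(\omega(L)-w-t_S\big),
\]
where $t_S=6s+3$. This is positive for $L\ne\emptyset$. By~\eqref{eq:ic} and~\eqref{eq:inc} we have $u(S,L)\ge(u(S,\emptyset)-d(L))_+$. So the loss is at least $A+\theta\sum_SF_S(u(S,\emptyset))$, where
\[
F_S(U)=\sum_L\epsilon^{|L|}\big(\omega(L)-w-t_S\big)\big(U-d(L)\big)_+ .
\]
The function $F_S$ is convex on $U\ge0$. By~\eqref{eq:slope}, its slope between $T+\pi(r-1)$ and $T+\pi(r)$ has the sign of $r-t_S$. Its set of minimizers is therefore exactly
\[
I_S=[T+\pi(6s+2),\,T+\pi(6s+3)]=T+20Bs+9B+[\lo(S),\hi(S)].
\]
Thus every mechanism has loss at least $\mathcal L_0=A+\theta\sum_S\min F_S$.

\step{Step 4: the target is computable.} On $I_S$, only the sets in~\eqref{eq:slope} with $r=t=t_S$ contribute to $F_S$, and their coefficients sum to zero. Hence
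\[
\min F_S=-\sum_{L\in\mathcal B}\epsilon^{|L|}\big(\omega(L)-w-t_S\big)d(L)-\epsilon^m\sum_{y<6s+3}(P+1+2y-t_S)\big(T+\pi(y)\big).
\]
The first sum is affine in $s$, and Lemma~\ref{lem:probe} computes its coefficients. Split the second sum into consecutive triples. Within a triple, a value of $\lo$ or $\hi$ occurs with multipliers $1,-2,1$. It cancels, because the factor $P+1+2y-t_S$ is affine in $y$. So $\min F_S$ is an explicit polynomial in $s$ of degree at most three, and $\mathcal L_0$ is computable in polynomial time.

\step{Step 5: when the target is met.} Suppose that a mechanism has loss $\mathcal L_0$. Then \eqref{eq:alloc} holds and $u(S,\emptyset)\in I_S$ for all $S$. If $i,j$ are low in $v$ and $v'$ has both raised, \eqref{eq:ic} and~\eqref{eq:alloc} give $u(v')\ge u(v^{+i})+u(v^{+j})-u(v)$. So
\begin{equation}\label{eq:g}
g(S)=u(S,\emptyset)-T-20Bs-9B
\end{equation}
is supermodular, and it lies between $\lo$ and $\hi$.

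Conversely, given such a $g$, put $u(S,L)=\big(T+20Bs+9B+g(S)-d(L)\big)_+$. View the expression in parentheses as a function of the set of high items. It is supermodular, and raising an item increases it by an amount between $0$ and that item's gap. Both properties pass to $u$, since $(a+\Delta)_+-a_+$ lies in $[0,\Delta]$ and is nondecreasing in $a$ and in $\Delta\ge0$. Define $q$ by~\eqref{eq:alloc}. For types $v,v'$ with coordinatewise maximum $\bar v$, these two properties give
\[
u(v')\ge u(\bar v)-\sum_{i:\,v_i>v'_i}(v_i-v'_i),\qquad
u(\bar v)\ge u(v)+\sum_{i:\,v'_i>v_i}\big(u(v^{+i})-u(v)\big).
\]
Adding them yields~\eqref{eq:ic}. So we have a mechanism, and all the bounds of Step 3 hold for it with equality. A loss of at most $\mathcal L_0$ is therefore achievable exactly when the required $g$ exists.
\end{proof}

\begin{remark}
Finding the outcome of an optimal mechanism at a single given type is EXP-hard as well. In Lemma~\ref{lem:sandwich}, let $a$ and $a'$ state that the machine accepts and that it rejects, and let $t$ be a new string whose only rule is $(a,a',t)$. Then $t$ is not derivable, so every optimal mechanism yields a valid $g$ through~\eqref{eq:g}. In this $g$ the true one of $a,a'$ is on, and they are not both on. The buyer's utility at one explicit type thus tells whether the machine accepts.
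\end{remark}

\section{Future Work}

Theorems~\ref{thm:det} and~\ref{thm:lot} use items with different distributions. For identically distributed items with large support, both problems are $\#$P-hard~\cite{LLW}, and we have determined the complexity only for the grand bundle. For a unit-demand buyer, item pricing is NP-complete~\cite{CDPSY}, while lottery pricing is known to be intractable unless $\mathrm P^{\mathrm{NP}}=\mathrm P^{\#\mathrm P}$~\cite{CDOPSY}. It would be interesting to know whether the latter is EXP-complete too.

A second question concerns precision. The instances of Theorems~\ref{thm:coins}--\ref{thm:det} are decided by polynomially many bits of the optimal revenue. Our proof of Theorem~\ref{thm:lot} gives no such guarantee, and we leave open the exact complexity of computing the optimal lottery revenue to a polynomial number of bits.

\end{document}
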